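\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\w{\omega}
\def\ep{\varepsilon}
\def\ti{\times}
\def\pa{\partial}

\title{\bf Floer Homology and Stabilized Knot Surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\addtocounter{section}{-1}

\begin{document}
\maketitle

\section{Introduction}

Let $Z$ be a closed symplectic 4-manifold containing a symplectic torus $T$ with trivial normal bundle. A fibered knot $K\subset S^3$ with exterior $E_K$ gives a new symplectic manifold
\begin{equation}
Z(K)\ =\ (Z\setminus\nu T)\ \cup\ (E_K\ti S^1).
\end{equation}
The Seiberg--Witten invariants of $Z(K)$ see $K$ only through its Alexander polynomial $\Delta_K$ ([FS]). In this paper we show that, for a suitable $Z$, the symplectic deformation class of the 6-manifold $Z(K)\ti S^2$ remembers much more. If $K$ is hyperbolic it determines the dilatation of the monodromy, and it determines the knot itself up to finitely many possibilities.

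\medskip

Two symplectic manifolds are {\it deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of symplectic forms. Donaldson's four--six question asks whether homeomorphic symplectic 4-manifolds $X$ and $X'$ are diffeomorphic exactly when their stabilizations $X\ti S^2$ and $X'\ti S^2$ are deformation equivalent. Evidence was given by Ruan [R], Ruan and Tian [RT], and Ionel and Parker [IP], who recovered $\Delta_K$ from the Gromov invariants of stabilized knot surgeries.

Hirschi and Wang [HW] then showed that diffeomorphic manifolds can have inequivalent stabilizations. In the other direction they proved that, for simply connected $X$ with $b^+>1$, the stabilization determines the Seiberg--Witten invariants. Whether it determines the smooth structure is open. All of these arguments rest on Chern classes or on counts of closed curves, and they leave open whether any finer information survives the product with $S^2$.

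\medskip

In section 1 we attach to classes $a\in H^1(M;\Z)$ and $A\in H_2(M;\Z)$ an integer $r_M(a,A)$, the {\it Floer rank}. It is the rank of a twisted Floer homology of a symplectic isotopy with flux $\w(A)\,a$. The flux moves when $\w$ moves, and this gives our first result.

\begin{theorem}\label{A}
Let $(M,\w)$ be a closed spin symplectic manifold of dimension at most six. Then $r_M(a,A)$ is unchanged along every path of symplectic forms.
\end{theorem}

The monodromy of a hyperbolic fibered knot is pseudo-Anosov; write $\lambda(K)$ for its dilatation. Ionel and Parker found that the Gromov series counts the periodic orbits of the monodromy with signs. The Floer ranks see these orbits without cancellation.

\begin{theorem}\label{B}
There is a closed spin symplectic 4-manifold $Z$ with $\pi_1Z=\Z$, and a symplectic torus $T\subset Z$, with the following property. Let $K$ be a hyperbolic fibered knot, let $F$ be the class of $T$, and let $a$ generate $H^1(Z(K);\Z)$. Then
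\begin{equation}\label{growth}
\lim_{m\to\infty}\ \frac1m\,\log\, r_{Z(K)\ti S^2}(a,mF)\ =\ \log\lambda(K)
\end{equation}
for a suitable sign of $a$. Moreover, the deformation class of $Z(K)\ti S^2$ determines both $\lambda(K)$ and $\Delta_K$, and each deformation class arises from only finitely many hyperbolic fibered knots.
\end{theorem}

Thus on this family the open implication of Donaldson's question holds up to a finite ambiguity. Sections 2 and 3 construct $Z$ and a good model of the monodromy. The main work is in section 4. The knot group dies in $Z(K)$, but we show that Floer cylinders cannot leave $E_K\ti S^1\ti S^2$, so the Floer complex still detects its conjugacy classes.

\medskip

Recall from [IP] that the {\it classical invariants} of a symplectic manifold are its diffeomorphism type, the class $[\w]$, and the homotopy class of its almost complex structure. In section 5 we apply Theorem \ref{B} to knots with a common Alexander polynomial.

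\begin{theorem}\label{C}
There are closed symplectic 4-manifolds $X_1,X_2,\dots$ with $\pi_1=\Z$ such that
\begin{enumerate}
\item[(a)] the $X_i$ are homeomorphic and have the same Seiberg--Witten invariants, as do their $d$-fold covers for every $d$;
\item[(b)] the products $X_i\ti S^2$ have the same classical invariants;
\item[(c)] no two of the $X_i\ti S^2$ are deformation equivalent.
\end{enumerate}
\end{theorem}

To our knowledge these are the first stabilizations to be distinguished when the classical and the Seiberg--Witten data all agree. The method needs $b_1>0$, so it says nothing about the simply connected manifolds $E(n,K)$ of [IP]. We also do not know whether the $X_i$ are diffeomorphic, and so we do not settle the open implication in general.

\medskip

The idea of using non-Hamiltonian Floer homology as an invariant is due to Seidel [S2]. He applied it to 4-manifolds with abelian fundamental group built from braids, noted that it depends on $[\w]$, and asked whether it is stronger than the known invariants. For the twisted version used here, Theorem \ref{C} shows that it is stronger than the Seiberg--Witten invariants. Related uses of flux appear in [L] and [S3]. The energy estimate in section 1 follows an idea of L\^e and Ono ([LO], [O]), which Zhang [Zh] applied to small changes of $\w$. The upper bound in Lemma \ref{crofton} adapts an argument of \c{C}ineli, Ginzburg and G\"urel [CGG].

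\section{Floer Ranks and Symplectic Deformations}

In this section $(M,\w)$ is closed, connected and spin, of dimension at most six. Since $c_1$ is even, no sphere has Chern number $-1$. Floer theory with domain-dependent almost complex structures can therefore be set up by classical transversality ([HS], [LO], [S1]), and we use its compactness and gluing theorems freely. All counts are mod 2.

Let $\Gamma=H_2(M;\Z)/\mbox{torsion}$. The Novikov ring $\Lambda_\w$ consists of the series $\sum_{B\in\Gamma}n_Be^B$, with $n_B\in\Z/2$, which have only finitely many terms with $\w(B)\le c$ for each $c$. It is an integral domain because $\Gamma$ is torsion-free.

Fix $a\in H^1(M;\Z)$ and $A\in\Gamma$. Choose a 1-periodic family of closed 1-forms $\alpha_t=\alpha+dH_t$ with
$$
[\alpha]\ =\ \w(A)\,a,
$$
and define $V_t$ by $\iota_{V_t}\w=\alpha_t$. Assume that the contractible 1-periodic orbits of $V_t$ are nondegenerate; we call them simply {\it orbits}. For a generic family $J_t$ of tame almost complex structures, consider the solutions $u:\R\ti S^1\to M$ of
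\begin{equation}\label{floer}
\pa_su+J_t(\pa_tu-V_t)=0
\end{equation}
which converge to orbits $x_\pm$ as $s\to\pm\infty$.

Join each orbit to the constant loop at a base point by a fixed cylinder. These reference cylinders close up $u$ to a torus $v:S^1\ti S^1\to M$. Let $B\in\Gamma$ be the class of $v$, let $b$ be the value of $a$ on the loop $s\mapsto v(s,0)$, and set
\begin{equation}\label{class}
[u]\ =\ B+bA\ \in\ \Gamma .
\end{equation}
The form $\Omega=\w+\alpha_t\wedge dt$ on $M\ti S^1$ is closed. Writing $\bar u(s,t)=(u(s,t),t)$, we have
\begin{equation}\label{action}
\int\bar u^*\Omega\ =\ \w([u])+{\cal A}(x_+)-{\cal A}(x_-),
\end{equation}
where ${\cal A}(x)$ is the integral of $\Omega$ over the reference cylinder of $x$. This identity is topological. For a solution of (\ref{floer}) its left side is the energy $\int\w(\pa_su,J_t\pa_su)$. Hence counting the solutions of index one with weights $e^{[u]}$ defines a differential on the free $\Lambda_\w$-module generated by the orbits.

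\begin{defn}
The {\em Floer rank} $r_M(a,A)$ is the dimension of the homology of this complex over the field of fractions of $\Lambda_\w$.
\end{defn}

The usual continuation maps show that it does not depend on $\alpha_t$, on $J_t$, or on the reference cylinders. It is natural under symplectomorphisms, and $r_M(-a,A)=r_M(a,-A)$.

\medskip

\noindent{\bf Proof of Theorem \ref{A}.} It suffices to show that the rank is locally constant in $\w$. Fix data $(\alpha_t,J_t)$ for $\w$ as above.

We first choose the perturbations. A generic submanifold of codimension two misses the orbits. Taking Thom forms, we get closed 2-forms $\eta_i$ which vanish near the orbits and represent a basis of $H^2(M;\R)$. By Moser's theorem it is enough to treat $\w_p=\w+\sum p_i\eta_i$ for small $p$.

Let ${\cal N}\subset M\ti S^1$ be a small open neighborhood of the graphs of the orbits. Subtracting local primitives from a representative of $a$ gives closed 1-forms $\beta_t$, of class $a$, that vanish on ${\cal N}$. Put
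$$
\alpha^p_t=\alpha_t+(\w_p(A)-\w(A))\,\beta_t,\qquad \Omega_p=\w_p+\alpha^p_t\wedge dt,
$$
and let $V^p_t$ be the $\w_p$-dual of $\alpha_t^p$. Then $\Omega_p=\Omega$ and $V^p=V$ on ${\cal N}$, and elsewhere the differences are $O(|p|)$.

By the Arzel\`a--Ascoli theorem there is a $\delta>0$ such that
\begin{equation}\label{gap}
\|\dot y-V_t(y)\|_{L^2}\ \ge\ 2\delta
\end{equation}
for every contractible loop $y$ whose graph is not contained in ${\cal N}$. In particular $V^p$ and $V$ have the same orbits when $p$ is small.

Next comes the energy estimate. Let $W_{s,t}$ be vector fields which equal $V_t$ on ${\cal N}$, and suppose that $W_{s,t}$ and $J_{s,t}$ are within $\ep<\delta$ of $V_t$ and $J_t$. Let $u$ be a solution of
\begin{equation}\label{cont}
\pa_su+J_{s,t}(\pa_tu-W_{s,t})=0
\end{equation}
joining two orbits, and put $E=\int|\pa_su|^2$. Let $I\subset\R$ be the set of $s$ for which the graph of $u(s,\cdot)$ is not contained in ${\cal N}$. By (\ref{gap}) and (\ref{cont}), $\|\pa_su(s,\cdot)\|_{L^2}\ge\delta/C$ for $s\in I$. Hence $|I|\le CE$, and the Cauchy--Schwarz inequality gives
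$$
\int_{I\ti S^1}|\pa_su|\ \le\ CE .
$$
Here and below the constants do not depend on $u$, $\ep$ or $p$. Since $|\pa_tu|\le C(1+|\pa_su|)$ and $\Omega_p-\Omega$ vanishes on ${\cal N}$, it follows that
$$
\Big|\int\bar u^*(\Omega_p-\Omega)\Big|\ \le\ C|p|\,E .
$$
On the other hand
$$
\bar u^*\Omega(\pa_s,\pa_t)=\w(\pa_su,J_{s,t}\pa_su)+\w(\pa_su,W_{s,t}-V_t).
$$
The last term is supported in $I\ti S^1$, so its integral is at most $C\ep E$ in absolute value. Thus for small $\ep$ and $p$ both $\int\bar u^*\Omega$ and $\int\bar u^*\Omega_p$ are at least $E/C$. By (\ref{action}), applied to $\Omega$ and to $\Omega_p$,
\begin{equation}\label{both}
E\ \le\ C\,(\w([u])+1)\qquad\mbox{and}\qquad E\ \le\ C\,(\w_p([u])+1).
\end{equation}

Now fix a small $p$. Choose $J'_t$ near $J_t$, taming $\w_p$ and generic for $V^p$. The complexes of $(V,J)$ and $(V^p,J')$ compute the Floer ranks of $\w$ and $\w_p$. Interpolating between the two sets of data gives continuation maps in both directions, and homotopies from their composites to the identity. We can make all the interpolations of the form (\ref{cont}). The stationary solutions are then regular because $J_{s,t}$ is close to $J_t$, and the others are regular for generic $J_{s,t}$.

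By (\ref{both}), a bound on either $\w([u])$ or $\w_p([u])$ bounds the energy, which is what Floer compactness requires. So the differentials, the continuation maps and the homotopies all have coefficients in the integral domain
$$
R=\Lambda_\w\cap\Lambda_{\w_p},
$$
and the usual identities among them hold term by term. The two complexes are therefore homotopy equivalent over $R$. The rank of a matrix over a domain does not change on passing to a larger domain, so the two Floer ranks agree. \qed

We will bound the Floer ranks from above by volume growth.

\begin{lemma}\label{crofton}
Let $\psi_t$ be the flow of a closed 1-form $\alpha$ of class $\w(A)a$. Let $U\subset M$ be a compact domain, and let $\delta>0$. There is a constant $C$ such that
$$
r_M(a,mA)\ \le\ C\cdot\mathrm{vol}\,(\mathrm{graph}\ \psi_m|_U)
$$
for every $m$ such that $\mathrm{dist}(y,\psi_m(y))\ge\delta$ for all $y\notin U$.
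\end{lemma}

\pf Choose functions $h_1,\dots,h_N$ whose Hamiltonian vector fields span every tangent space, and let $g_b$ be the time-one flow of $\sum b_ih_i$. For $b$ in a small closed ball ${\cal B}\subset\R^N$ the map $g_b$ moves points by less than $\delta$, and
$$
\Phi:{\cal B}\ti M\to M\ti M,\qquad \Phi(b,x)=(g_b(x),x)
$$
is a submersion.

The point $x$ is fixed by $\psi_m g_b$ exactly when $\Phi(b,x)$ lies on the graph of $\psi_m$, and then $g_b(x)\in U$. So the pairs $(b,x)$ of this kind form an $N$-manifold of volume at most $C\cdot\mathrm{vol}(\mathrm{graph}\,\psi_m|_U)$, with $C$ depending only on $\Phi$. Projecting this manifold to ${\cal B}$, we get the same bound for $\int_{\cal B}\#\mathrm{Fix}(\psi_mg_b)\,db$. By Sard's theorem the fixed points are nondegenerate for almost all $b$. Finally, $\psi_mg_b$ is the time-one map of a family $m\alpha+dH_t$, so the number of its fixed points bounds $r_M(a,mA)$. \qed

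\section{The Manifolds $Z(K)$}

We need a manifold in which one circle of $T$ survives, the other dies, and the linking circle of $T$ has infinite order in the complement. It is built by symplectic sums, in the manner of Gompf [G].

Give $T^4=\R^4/\Z^4$ the coordinates $(x,y,\mu,\theta)$ and the form $dx\wedge dy+d\mu\wedge d\theta$. We use the same letters for the coordinate loops. Fix a disk $D$ in the $(x,y)$-torus, let $T$ be the $(\mu,\theta)$-torus over its center, and put
$$
\nu T=D\ti T,\qquad Y=\pa(\nu T),\qquad \ell=\pa D .
$$
In the 3-manifold $(T^2\setminus D)\ti S^1_\theta$ choose disjoint knots $k_1,k_2,k_3$, along which $\theta$ is strictly increasing, in the free homotopy classes of
$$
(x\theta)^2,\qquad (y\theta)^3,\qquad (x\theta y\theta)^7 .
$$
The tori $k_i\ti S^1_\mu$ are symplectic and have trivial normal bundles. Define $Z$ by summing each of them with a K3 surface along an elliptic fiber. The framings can be chosen so that $Z$ is spin ([G], Proposition 1.2). Note that $b^+(Z)>1$.

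Let $N$ be the complement in the $(x,y,\theta)$-torus of open tubes about the $k_i$. Then $Z$ is the union of $N\ti S^1_\mu$, with its original symplectic form, and three compact {\it K3 pieces}.

\medskip

Now let $K$ be a fibered knot of genus $g$, with fiber $S^\circ$ and an area form $\sigma$ on $S^\circ$. By a {\it monodromy} of $K$ we mean an area-preserving diffeomorphism $f$ of $S^\circ$, equal to the identity near the boundary, whose mapping torus is $E_K$, and for which the boundary orbits of the suspension flow are meridians. Write $\mu:E_K\to S^1$ for the fibration and $\pa_\mu$ for the suspension flow. Then
$$
W=E_K\ti S^1_\theta
$$
carries the symplectic form $\sigma+d\mu\wedge d\theta$. Near its boundary this is a product, so we can glue $W$ into $Z$ in place of $\nu T$. The result is $(Z(K),\w)$. The loop $\mu$ becomes the meridian of $K$, and $\ell$ becomes its longitude.

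By Moser's theorem, different choices of $\sigma$ and $f$ give deformation equivalent manifolds, by a diffeomorphism that is the identity outside $W$. We write $F$ for the class of a $(\mu,\theta)$-torus in $Y$. It generates $H_2(W)$, and $\w(F)=1$, $c_1(F)=0$.

The degree one map from $E_K$ to a solid torus gives a map $\pi:Z(K)\to Z$ which is the identity outside $W$. It is an isomorphism on homology by the Mayer--Vietoris sequence, and we use it to identify the homology and cohomology of the two manifolds.

\begin{lemma}\label{top}
(a) The kernel of $\pi_1Y\to\pi_1(Z\setminus\nu T)$ is generated by $\mu$.

\noindent (b) $\pi_1Z(K)$ is infinite cyclic, generated by $\theta$, and $\pi_1E_K$ maps to it trivially.

\noindent (c) $c_1(Z(K))=c_1(Z)-2gF$ and $[\w]=[\w_Z]+cF$, where $c=\mathrm{area}(S^\circ)-\mathrm{area}(D)$. In particular $Z(K)$ is spin.
\end{lemma}

\pf The complement of a fiber in K3 is simply connected, so the sums kill $\mu$ and the $k_i$. The loop $\theta$ is central. Setting $g_1=x\theta$ and $g_2=y\theta$, we obtain
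$$
\pi_1(Z\setminus\nu T)=G\ti\langle\theta\rangle,\qquad G=\langle g_1,g_2\ |\ g_1^2,\ g_2^3,\ (g_1g_2)^7\rangle,
$$
and $\ell$ represents $[g_1,g_2]$. In the Fuchsian representation of the triangle group $G$ this commutator has trace $4\cos^2(\pi/7)-1>2$, so it has infinite order. This proves (a).

The group $\pi_1E_K$ is normally generated by $\mu$, so it dies in $Z(K)$, and $\ell$ dies with it. As $G$ is perfect, the quotient of $G$ by $[g_1,g_2]$ is trivial. This proves (b), and the same argument gives $\pi_1Z=\Z$.

For (c), the structures on $Z(K)$ and $Z$ agree outside $W$, and $H^2(W,\pa W)$ is generated by the dual of $F$. The coefficients are found by comparing $S^\circ$ with $D$. \qed

The form $d\theta-dx-dy$ has period zero on each $k_i$. After adding an exact form we may assume that it vanishes near $\pa N$ and equals $d\theta$ near $D\ti S^1_\theta$. Pull it back to $N\ti S^1_\mu$, and extend it by zero over the K3 pieces and by $d\theta$ over $W$. This gives a closed 1-form $\alpha$ on $Z(K)$ whose class $a$ generates $H^1(Z(K);\Z)$. Let $V$ be the vector field dual to $\alpha$. Then
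\begin{equation}\label{V}
V=\pa_\mu\qquad\mbox{near }W .
\end{equation}

We will need to vary $[\w]$ without losing control of this flow. Let $Q$ be the closure of $(N\ti S^1_\mu)\setminus\nu T$. Call a form $\w+\eta$ {\it admissible} if its class is rational and $\eta$ is a small closed form that vanishes near $W$ and is invariant under rotation of $\mu$ on $Q$. Equation (\ref{V}) holds for every admissible form. Since $V=\pa_\mu$ near $Y$, the restriction of $V$ to $Z\setminus\nu T$ extends by $\pa_\mu$ to a vector field $V_Z$ on $Z$.

\begin{lemma}\label{adm}
(a) Every rational class which is close to $[\w]$ and has value 1 on $F$ contains an admissible form.

\noindent (b) For an admissible form, the flow of $V_Z$ has zero topological entropy.
\end{lemma}

\pf (a) A class which is zero on $F$ restricts to zero on $W$, so it has a representative $\eta$ that vanishes near $W$. Let $\bar\eta$ be its average over the $\mu$-circles on a neighborhood of $Q$. The homotopy formula gives $\eta-\bar\eta=d\beta$, where $\beta$ vanishes near $Y$. Cut off $\beta$ in the K3 pieces and subtract $d\beta$ from $\eta$. Doing this for a basis of classes gives small representatives of small classes.

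(b) The field $V_Z$ vanishes on the K3 pieces. On $N\ti S^1_\mu$ it is invariant under rotation of $\mu$, so it projects to a vector field on $N$. The contraction $\iota_{\pa_\mu}(\w+\eta)$ is a closed 1-form on $N$, close to $d\theta$, with rational periods. Its leaves are therefore the compact fibers of a map $N\to S^1$. It annihilates $V_Z$, because $\alpha(\pa_\mu)=0$. So the projected flow preserves each fiber. A flow on a compact surface has zero entropy [Yg]. By Theorems 17 and 19 of [B], the same then holds for the flow on $N$ and for its circle extension. \qed

\section{Smoothing the Monodromy}

From now on $K$ is hyperbolic and $\lambda=\lambda(K)$. Collapse $\pa S^\circ$ to a point $p$ to get a closed surface $S$. By Thurston's theorem the monodromy is isotopic, relative to $p$, to a pseudo-Anosov homeomorphism $f_0$ (see [FLP]). Let $\Sigma$ be the finite set consisting of $p$ and the singular points of $f_0$. The surface has a flat metric with cone points in $\Sigma$, and in flat coordinates the derivative of $f_0$ is $\pm\mathrm{diag}(\lambda,\lambda^{-1})$.

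Near a point with $k$ prongs use polar coordinates $(\varrho,\phi)$, with $\phi\in\R/k\pi\Z$, and declare $\varrho e^{2i\phi/k}$ to be a smooth chart. The flat area form $\sigma$ is then smooth, and the flat metric is uniformly equivalent to a smooth metric. The next lemma slows down $f_0$ near $\Sigma$, much as Gerber and Katok do in [GK].

\begin{lemma}\label{smooth}
Let $\ep>0$, and let $O$ be a union of small disks centered at the points of $\Sigma$. There is an area-preserving diffeomorphism $f$ of $S$ which equals $f_0$ outside $O$, is the identity near $p$, restricts to a monodromy of $K$ on the complement of a small disk about $p$, and satisfies
$$
\|Df^m\|\ \le\ C(\lambda+\ep)^{|m|}\qquad\mbox{for all }m\in\Z .
$$
\end{lemma}

\pf Near a point of $\Sigma$ we have $f_0=R\circ\varphi$, where $R$ is an isometry of cones and $\varphi$ is the time-one Hamiltonian flow of
$$
H_0=\pm\tfrac12(\log\lambda)\,\varrho^2\sin2\phi .
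$$
The flat Hessian of $H_0$ has norm $\log\lambda$. Let $\chi(\varrho)$ be a cutoff function which is 0 near $\varrho=0$ and 1 outside a very small disk. Making it vary slowly as a function of $\log\varrho$, we can arrange that $|\varrho\chi'|$ and $|\varrho^2\chi''|$ are at most any given $\ep'$. The Hessian of $\chi H_0$ then has norm at most $\log\lambda+C\ep'$.

Replace $H_0$ by $\chi H_0$ at each point of $\Sigma$. The new map is smooth, since it equals $R$ near $\Sigma$. It preserves area, and its derivative has flat norm at most $\lambda e^{C\ep'}$.

On a small disk about $p$ this map is a rotation. Compose it there with a twist $(\varrho,\phi)\mapsto(\varrho,\phi+b(\varrho))$, where $b$ is constant near $0$ and $|\varrho b'|\le\ep'$. The constant $b(0)$ is arbitrary. So we can make the map the identity near $p$, with any prescribed number of boundary twists, and we choose the number that gives a monodromy of $K$. For small $\ep'$ the derivative has flat norm at most $\lambda+\ep$. The same holds for the inverse, as $f$ preserves area. \qed

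Call a periodic orbit of $f_0$ {\it regular} if it misses $\Sigma$. Let $N_m$ be the number of regular orbits whose period divides $m$. The number of fixed points of $f_0^m$ has exponential growth rate $\log\lambda$ ([FLP]), and therefore
\begin{equation}\label{Nm}
\lim_{m\to\infty}\frac1m\log N_m=\log\lambda .
\end{equation}

\begin{lemma}\label{nielsen}
Fix $m$ and let $O$ be sufficiently small. Then $f=f_0$ near each regular orbit whose period divides $m$. The corresponding closed flow line of length $m$ in $E_K$ is not freely homotopic to a loop in $\pa E_K$, nor to any other closed flow line of length $m$.
\end{lemma}

\pf For $f_0$ itself this is the standard fact that distinct fixed points of a pseudo-Anosov map are not Nielsen equivalent to each other or to the puncture (cf. [BK]). Indeed, a lift of $f_0^m$ to the metric completion of the universal cover of $S\setminus\{p\}$ cannot fix two points. It would preserve the geodesic between them while multiplying its two transverse measures by $\lambda^{\pm m}$.

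As $O$ shrinks, $f$ converges uniformly to $f_0$, so the fixed points of $f^m$ lie near those of $f_0^m$. Near a regular one the two maps agree. Every other closed flow line of length $m$ lies in a thin tube about a singular orbit or about the knot. It is therefore freely homotopic to an iterate of that singular orbit, or to a loop in $\pa E_K$. \qed

\section{The Floer Ranks of $Z(K)\ti S^2$}

Let $M=Z(K)\ti S^2$ with a product form. It is spin, and its second homology is torsion-free. Write $r(A)=r_M(a,A)$. By Theorem \ref{A} we may compute $r(A)$ with any monodromy, any admissible form and any area on $S^2$, and the choices may depend on $A$.

\begin{prop}\label{lower}
$r(mF)\ge 2N_m$ for every $m\ge1$.
\end{prop}

\pf Choose $f$ as in Lemma \ref{nielsen}. Since $\w(F)=1$, the unperturbed vector field for the class $A=mF$ is $mV$, which is $m\pa_\mu$ on $W\ti S^2$. Each regular orbit with period dividing $m$ gives a closed flow line $\gamma\subset E_K$, and hence a manifold
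$$
P_\gamma=\gamma\ti S^1_\theta\ti S^2\ \cong\ T^2\ti S^2
$$
of fixed points of the time-one map. It is a clean fixed component, because $Df^m$ is hyperbolic at regular points. The 1-periodic orbits through $P_\gamma$ are contractible in $M$ by Lemma \ref{top}(b). We will find two Floer homology classes for each $\gamma$.

\medskip

\noindent{\it Step 1: the perturbation.} A closed neighborhood of $Y\ti S^2$, the {\it neck}, has coordinates in which the form is
$$
d\rho\wedge d\phi+d\mu\wedge d\theta+\w_{S^2}.
$$
Here $Y=\{\rho=0\}$, and $\phi\in\R/\Z$ runs along $\ell$. Perturb $m\alpha$ by a Hamiltonian of size $\ep$, chosen as follows.

On the neck the Hamiltonian is $\ep\rho$. The vector field there is $m\pa_\mu-\ep\pa_\phi$, so no orbit meets the neck. Near each $P_\gamma$ use the standard Morse--Bott perturbation, with a Morse function on $T^2\ti S^2$ that has exactly eight critical points. It produces eight nondegenerate orbits, the {\it $\gamma$-orbits}. Their Morse indices are
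$$
0,\ 1,\ 1,\ 2,\ 2,\ 3,\ 3,\ 4 .
$$
Elsewhere the Hamiltonian is generic. For small $\ep$ every orbit is close to an unperturbed one. By Lemma \ref{nielsen}, the $\gamma$-orbits are then the only orbits in their free homotopy class in $W\ti S^2$.

Take $J_t$ to be a fixed product structure on the neck, with $J\pa_\rho=\pa_\phi$, and generic elsewhere, close to a structure independent of $\ep$. This gives enough transversality. Every Floer cylinder has its ends outside the neck, and a simple holomorphic sphere inside the neck is a factor $\{\mathrm{pt}\}\ti S^2$, which is regular.

\medskip

\noindent{\it Step 2: a Floer cylinder $u$ with one end at a $\gamma$-orbit stays in $W\ti S^2$.} Where $u$ maps to the neck, equation (\ref{floer}) says that the locally defined function
$$
\rho\circ u+i\,(\phi\circ u+\ep t)
$$
is holomorphic in $s+it$. Suppose that $u$ leaves $W\ti S^2$. Then it crosses a level $\rho=\rho_0$, close to 0 and just outside $W$, where $\rho_0$ is a regular value. The preimage of this level is a nonempty finite union of circles. By the Cauchy--Riemann equations, $d(\phi\circ u+\ep t)$ vanishes nowhere along these circles.

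Suppose that one of the circles is contractible in $\R\ti S^1$, and let $c$ be an innermost one. Then $\int_cdt=0$, so $\int_cd(\phi\circ u)\ne0$. Thus the class of $u(c)$ in $\pi_1Y=\Z^3$ has nonzero $\ell$-coefficient. The disk bounded by $c$ lies on one side of the level, so this class is trivial in $\pi_1W$ or in $\pi_1(Z\setminus\nu T)$. The first is impossible because $\pa E_K$ is incompressible. The second is impossible by Lemma \ref{top}(a).

Hence all the circles are essential. The one nearest to the given end bounds a half-cylinder on the side of $W$. This homotopes the $\gamma$-orbit into $Y\ti S^2$ inside $W\ti S^2$, contradicting Lemma \ref{nielsen}.

So $u$ stays in $W\ti S^2$, and its other end is a $\gamma$-orbit for the same $\gamma$. The eight $\gamma$-orbits therefore span a direct summand of the Floer complex.

\medskip

\noindent{\it Step 3: the differential on this summand.} Let ${\cal L}$ be the component of the free loop space of $W$ containing the orbits through $\gamma\ti S^1_\theta$. A loop in ${\cal L}$ sweeps out a torus, and so has invariants $B$ and $b$ as in (\ref{class}). We claim that
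\begin{equation}\label{res}
B+b\,(mF)=0\qquad\mbox{and}\qquad c_1(B)=0 .
\end{equation}
Sliding an orbit along $\gamma$ gives $B=0$ and $b=0$. Moving it once around $S^1_\theta$ gives the torus $\theta=s$, $\mu=mt$, for which $B=-mF$ and $b=1$. So (\ref{res}) holds for these two loops. Now $W$ is aspherical, and a nontrivial non-peripheral element of a hyperbolic knot group has cyclic centralizer. Hence $\pi_1{\cal L}\cong\Z^2$, and our two loops generate a subgroup of finite index. As $\Gamma$ is torsion-free, the claim follows.

Choose the reference cylinders of the $\gamma$-orbits to differ by paths of loops near the orbits through $P_\gamma$. By (\ref{res}), a Floer cylinder between two $\gamma$-orbits has $[u]=k[S^2]$ for some integer $k$. Its energy is $k\,\w(S^2)+O(\ep)$. With the appropriate sign of the Morse function, its index is
$$
i(x_-)-i(x_+)+4k,
$$
where $i$ is the Morse index.

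The cylinders with $k=0$ have energy $O(\ep)$, so for small $\ep$ they stay near the orbits through $P_\gamma$. They form the local Floer complex of $P_\gamma$. By Po\'zniak's theorem on clean intersections [P], applied to the diagonal and the graph of the time-one map, the homology of this complex is $H_*(P_\gamma;\Z/2)$. This has dimension eight, so the count of these cylinders is zero.

Finally, $0\le i\le4$. So a cylinder of index one that has an end with $i=2$ must have $k=0$. The two $\gamma$-orbits with $i=2$ therefore span a direct summand with zero differential. Summing over $\gamma$ proves the proposition. \qed

\begin{prop}\label{upper}
Let $\log^+x=\log\max(x,1)$.

\noindent (a) If $A=\pm F$, then $\ \limsup\frac1m\log^+ r(mA)\le\log\lambda$.

\noindent (b) If $A\in H_2(M;\Z)$ is not an integer multiple of $F$, then $\ \liminf\frac1m\log^+r(mA)=0$.
\end{prop}

\pf Take $f$ as in Lemma \ref{smooth}, and give $M$ the product of an admissible form with an area form. Let $\tau$ be the value of this form on $A$, and let $\psi_t$ be the flow of $\tau V$. It preserves both $W\ti S^2$ and the closure $U$ of its complement.

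On $U$ the flow is the restriction of the flow of $\tau V_Z$ on the closed manifold $Z\ti S^2$. That flow has zero entropy by Lemma \ref{adm}(b). Yomdin's theorem [Yo] bounds the volume growth of a $C^\infty$ map by its entropy, so
\begin{equation}\label{subexp}
\mathrm{vol}\,(\mathrm{graph}\ \psi_m|_U)=e^{o(m)} .
\end{equation}

(a) Here $\tau=\pm1$. On $W\ti S^2$ the map $\psi_m$ is given by $f^{\pm m}$ on each fiber $S^\circ$, and by the identity in the other directions. Since $f$ preserves area, only one singular value of $D\psi_m$ can be large. By Lemma \ref{smooth}, this part of the graph has volume at most $C(\lambda+\ep)^m$. Lemma \ref{crofton}, applied to all of $M$, now bounds the limit superior by $\log(\lambda+\ep)$. The ranks do not depend on $f$, so we can let $\ep\to0$.

(b) By Lemma \ref{adm}(a), and by varying the area of $S^2$, we can arrange that $\tau\notin\Z$. Let $\delta>0$ be the distance from $\tau$ to $\Z$. For at least one of any two consecutive values of $m$, the distance from $m\tau$ to $\Z$ is at least $\delta/2$. For these $m$ the map $\psi_m$ shifts $\mu$ by at least $\delta/2$ on $W\ti S^2$, and so moves every point outside $U$ by a definite amount. Now apply Lemma \ref{crofton} and (\ref{subexp}). \qed

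\section{Stabilized Symplectic Structures}

We can now assemble the main results.

\medskip

\noindent{\bf Proof of Theorem \ref{B}.} Formula (\ref{growth}) follows from (\ref{Nm}) and Propositions \ref{lower} and \ref{upper}(a).

Let $K'$ be a second hyperbolic fibered knot, and let
$$
h:Z(K')\ti S^2\to Z(K)\ti S^2
$$
be a deformation equivalence. We use primes for the objects attached to $K'$. Since $H^1=\Z$, we have $h^*a=\pm a'$. So Theorem \ref{A} gives
$$
r'(mF')=r(mA)\qquad\mbox{for all }m,\qquad\mbox{where }A=\pm h_*F'.
$$
By (\ref{growth}) these numbers grow exponentially, at the rate $\log\lambda(K')>0$. Proposition \ref{upper}(b) then shows that $h_*F'$ is an integer multiple of $F$. The same holds for $h^{-1}$, so $h_*F'=\pm F$. Proposition \ref{upper}(a) now gives $\lambda(K')\le\lambda(K)$, and by symmetry the two dilatations are equal.

For the Alexander polynomial we use Theorem 5.2 and Lemma 6.3 of [IP]. Together they say that the genus one Gromov series of $Z(K)\ti S^2$ for the multiples of $F$ is
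$$
\left(Gr^F(Z)\cdot\Delta_K(t)\right)^2,
$$
where both factors are power series with constant term 1. If $h_*F'=F$, the series for $K$ and $K'$ agree. If $h_*F'=-F$, both are equal to 1, because classes of negative area carry no curves. In either case $\Delta_K=\Delta_{K'}$. In particular the knots have the same genus.

On a once-punctured surface of fixed genus there are only finitely many conjugacy classes of pseudo-Anosov maps with a given dilatation ([FM], Theorem 14.9). The conjugacy class determines the knot complement, and the complement determines the knot up to mirror image [GL]. So there are only finitely many possibilities for $K'$. \qed

It remains to compare the manifolds smoothly.

\begin{lemma}\label{slice}
If $K$ is slice, there are a homeomorphism $Z(K)\to Z$ and a diffeomorphism $Z(K)\ti S^2\to Z\ti S^2$ which induce the same maps on cohomology as $\pi$ and $\pi\ti\mathrm{id}$.
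\end{lemma}

\pf Let $C\subset S^3\ti[0,1]$ be the exterior of a concordance from $K$ to the unknot. Then
$$
{\cal W}=\big((Z\setminus\nu T)\ti[0,1]\big)\ \cup\ (C\ti S^1_\theta)
$$
is a smooth cobordism from $Z(K)$ to $Z$. The map $\pi$ extends to a retraction of ${\cal W}$ onto $Z$, because a solid torus is aspherical.

The group $\pi_1C$ is normally generated by the meridian. As in Lemma \ref{top}(b), it follows that $\pi_1{\cal W}=\Z$, generated by $\theta$. By excision, the homology of the universal cover of ${\cal W}$ relative to either end is the homology of $C$ relative to the corresponding knot exterior, which is zero. So ${\cal W}$ is an $h$-cobordism, and it is an $s$-cobordism since the Whitehead group of $\Z$ vanishes. It is a topological product by [FQ], and ${\cal W}\ti S^2$ is a smooth product by the $s$-cobordism theorem. \qed

\noindent{\bf Proof of Theorem \ref{C}.} Kanenobu [K] constructed infinitely many hyperbolic fibered ribbon knots of genus two with the same two-variable polynomial, and hence the same Alexander polynomial. By Theorem \ref{B} we can choose among them $K_1,K_2,\dots$ so that, with $X_i=Z(K_i)$, no two of the $X_i\ti S^2$ are deformation equivalent. This is (c). Use the same area for all the fibers $S^\circ$, and the same area for all the spheres.

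By Lemma \ref{slice} the $X_i$ are homeomorphic. The $d$-fold cover of $Z(K)$ is obtained from the $d$-fold cover $Z_d$ of $Z$ by the same knot surgery, performed on the connected preimage of $T$. This torus is symplectic, and $b^+(Z_d)>1$. The knot surgery formula ([FS]; see [MT] and [T] for manifolds that are not simply connected) says that the surgery multiplies the Seiberg--Witten series by the symmetrized polynomial $\Delta_K(t^2)$. This proves (a).

By Lemmas \ref{slice} and \ref{top}(c), there are diffeomorphisms between the $X_i\ti S^2$ which preserve $[\w]$ and $c_1$. On a 6-manifold with torsion-free $H^2$, the class $c_1$ determines the homotopy class of the almost complex structure [W]. This proves (b). \qed

\medskip

\noindent{\bf Remark.} The 4-manifolds $X_i$ are themselves pairwise deformation inequivalent, since their stabilizations are. So there are two possibilities. Either they include infinitely many smooth structures with the same Seiberg--Witten invariants in all finite covers, or a single smooth 4-manifold carries infinitely many symplectic structures that remain inequivalent after stabilization.

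\begin{thebibliography}{CGG}

\bibitem[BK]{BK} J. Birman and M. Kidwell, {\it Fixed points of pseudo-Anosov diffeomorphisms of surfaces}, Adv. Math. 46 (1982).

\bibitem[B]{B} R. Bowen, {\it Entropy for group endomorphisms and homogeneous spaces}, Trans. Amer. Math. Soc. 153 (1971).

\bibitem[CGG]{CGG} E. \c{C}ineli, V. Ginzburg and B. G\"urel, {\it Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective}, arXiv:2111.03983.

\bibitem[FM]{FM} B. Farb and D. Margalit, {\it A Primer on Mapping Class Groups}, Princeton, 2012.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\it Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[FS]{FS} R. Fintushel and R. Stern, {\it Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, {\it Topology of 4-Manifolds}, Princeton, 1990.

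\bibitem[GK]{GK} M. Gerber and A. Katok, {\it Smooth models of Thurston's pseudo-Anosov maps}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[G]{G} R. Gompf, {\it A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem[GL]{GL} C. Gordon and J. Luecke, {\it Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989).

\bibitem[HW]{HW} A. Hirschi and L. Wang, {\it On Donaldson's 4-6 question}, arXiv:2309.07041.

\bibitem[HS]{HS} H. Hofer and D. Salamon, {\it Floer homology and Novikov rings}, The Floer Memorial Volume, Birkh\"auser, 1995.

\bibitem[IP]{IP} E.-N. Ionel and T. Parker, {\it Gromov invariants and symplectic maps}, Math. Ann. 314 (1999). Numbering follows arXiv:dg-ga/9703013.

\bibitem[K]{K} T. Kanenobu, {\it Infinitely many knots with the same polynomial invariant}, Proc. Amer. Math. Soc. 97 (1986).

\bibitem[LO]{LO} H. V. L\^e and K. Ono, {\it Symplectic fixed points, the Calabi invariant and Novikov homology}, Topology 34 (1995).

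\bibitem[L]{L} Y.-J. Lee, {\it Non-contractible periodic orbits, Gromov invariants, and Floer-theoretic torsions}, arXiv:math/0308185.

\bibitem[MT]{MT} G. Meng and C. Taubes, {\it SW = Milnor torsion}, Math. Res. Lett. 3 (1996).

\bibitem[O]{O} K. Ono, {\it Floer--Novikov cohomology and the flux conjecture}, Geom. Funct. Anal. 16 (2006).

\bibitem[P]{P} M. Po\'zniak, {\it Floer homology, Novikov rings and clean intersections}, Northern California Symplectic Geometry Seminar, Amer. Math. Soc., 1999.

\bibitem[R]{R} Y. Ruan, {\it Symplectic topology on algebraic 3-folds}, J. Differential Geom. 39 (1994).

\bibitem[RT]{RT} Y. Ruan and G. Tian, {\it Higher genus symplectic invariants and sigma models coupled with gravity}, Invent. Math. 130 (1997).

\bibitem[S1]{S1} P. Seidel, {\it $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

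\bibitem[S2]{S2} P. Seidel, {\it Braids and symplectic four-manifolds with abelian fundamental group}, arXiv:math/0202135.

\bibitem[S3]{S3} P. Seidel, {\it Abstract analogues of flux as symplectic invariants}, arXiv:1108.0394.

\bibitem[T]{T} C. Taubes, {\it The Seiberg--Witten invariants and 4-manifolds with essential tori}, Geom. Topol. 5 (2001).

\bibitem[W]{W} C. T. C. Wall, {\it Classification problems in differential topology V}, Invent. Math. 1 (1966).

\bibitem[Yo]{Yo} Y. Yomdin, {\it Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[Yg]{Yg} L.-S. Young, {\it Entropy of continuous flows on compact 2-manifolds}, Topology 16 (1977).

\bibitem[Zh]{Zh} J. Zhang, {\it Symplectic structure perturbations and continuity of symplectic invariants}, arXiv:1610.00516.

\end{thebibliography}
\end{document}
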